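\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{ppn}{Proposition}[section]
\newtheorem{lem}[ppn]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}

\begin{document}
\title[The Coulomb gas in dimensions 8 and 24]{Crystallization and charge fluctuations of the Coulomb gas in dimensions eight and twenty-four}
\author{Claude}
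\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of points of a Coulomb gas in a smooth domain has been predicted to be asymptotically Gaussian, with a variance of the order of the surface area. Chatterjee, and Ganguly and Sarkar, established the order of the variance, up to logarithms, for a hierarchical model. We study the true Coulomb interaction in the same normalization, in dimensions $8$ and $24$. We prove that for every $\beta>0$ the gas crystallizes. On the torus it has the long-range orientational order of the $E_8$ or Leech lattice for every large number $n$ of points, and long-range positional order when $n^{1/d}$ is an even integer. In a harmonic trap it consists of crystalline grains of macroscopic size. On the torus, with $n^{1/d}$ even, we then settle the fluctuation predictions. The surface law holds for balls. The central limit theorem fails for every ball. For some smooth convex domains the surface law fails as well, and the variance is at least of order $n^{2-4/d}$, more than for independent points. The main step is a stability theorem: a configuration with excess energy $\eps$ per particle is crystalline on all scales well below $1/\eps$, whatever defects it contains.
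\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $d\ge3$ and let $g(x)=c_d|x|^{2-d}$ solve $-\Delta g=\delta_0$. The Coulomb gas is the law of $n$ points with density proportional to
\begin{equation}\label{gas}
\exp\Big(-\beta\sum_{i\ne j}g(x_i-x_j)-\beta n\sum_iV(x_i)\Big),
\end{equation}
or its periodic version on the unit torus. Two old questions about it are how much the number $N(U)$ of points in a domain $U$ fluctuates, and whether the points form a crystal.

The normalization \eqref{gas}, with $\beta$ fixed, is the one used in \cite{cha,GS,CH}. Neighbouring points are at distance about $n^{-1/d}$, so the inverse temperature seen at the microscopic scale is $b=\beta n^{1-2/d}$. For fixed $\beta$ this tends to infinity, and the two questions are closely linked.

\subsection{Fluctuation theory}
Martin and Yalcin \cite{MY}, Lebowitz \cite{Leb83}, and Jancovici, Lebowitz and Manificat \cite{JLM} argued that charge fluctuations are Gaussian and governed by the surface area. Transferred to \eqref{gas}, as in \cite[Section 1.1]{GS}, the prediction for a smooth domain is
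\begin{equation}\label{conj}
\Var N(U)\asymp n^{\frac{d-1}d},\qquad
\frac{N(U)-\E N(U)}{n^{\frac{d-1}{2d}}}\ \text{ is asymptotically Gaussian.}
\end{equation}
Chatterjee \cite{cha} replaced $g$ by a hierarchical kernel and proved the first statement, up to a logarithm, for $d=3$. Ganguly and Sarkar \cite{GS} reached every dimension by describing the hierarchical ground states exactly. They also showed that smooth linear statistics have variance $O(n^{(d-2)/d})$, which is sharp for that model, and they left the central limit theorem as an open problem. Large fluctuations of the planar hierarchical model are treated in \cite{NY}.

Less is known for the Euclidean kernel. Lebl\'e \cite{Leble} proved that the planar gas is hyperuniform. For $d\ge3$, Serfaty \cite{Ser} and Cohen and Hern\'andez \cite{CH} bounded the fluctuations of smooth linear statistics by $O(n^{1-2/d})$; see also \cite{AS,LR}. This improves on independent points only when $d=3$.

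\subsection{Ground states}
The crystallization conjecture \cite{BL} predicts that configurations of low energy are close to lattices. Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV} proved that the $E_8$ and Leech lattices are universally optimal, and are the only optima among periodic configurations. Petrache and Serfaty \cite{PS} deduced that they minimize the Coulomb energy per particle. Uniqueness among stationary point processes is addressed in \cite{CCV}, and stability for the sphere packing problem in \cite{BRR}. In the plane, the optimality of the triangular lattice was recently obtained in \cite{OAI,MS}. Muratov and Simon \cite{MS} also prove rigidity estimates in terms of the excess energy and study minimizers on incompatible tori.

Optimality per particle does not by itself give long-range order, since a mosaic of large, randomly rotated crystals has the same energy to leading order. At positive temperature, order has been proved for models of solids in which a reference lattice is built in, for example in \cite{HMR,GT}. In \eqref{gas} there is no reference lattice, and no kind of defect is excluded.

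\subsection{Our contributions}
We treat the Euclidean gas for $d\in\{8,24\}$.
\begin{enumerate}
\item We prove that it has long-range order for every fixed $\beta>0$. For orientational order, no compatibility between $n$ and the container is needed.
\item We use this to decide \eqref{conj} on the torus. The variance statement is true for balls, but both statements are false in general.
\end{enumerate}
Thus in these dimensions the hierarchical model is not a reliable guide to the gas it imitates. The predictions of \cite{MY,Leb83,JLM} were made for fluid states at fixed $b$, and we do not contradict them in that setting.

\section{Model definitions and main results}
Throughout, $d\in\{8,24\}$, and $\Lambda$ is the $E_8$ lattice or the Leech lattice. It is even and self-dual, and its nonzero vectors have lengths in
\[
\cS=\{\sqrt{2j}:j\ge j_0\},\qquad j_0=1\ \ (d=8),\qquad j_0=2\ \ (d=24).
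\]
The \emph{periodic gas} has density proportional to $\exp(-\beta\sum_{i\ne j}G(x_i-x_j))$ on $(\R^d/\Z^d)^n$, where $-\Delta G=\delta_0-1$. The \emph{trapped gas} is \eqref{gas} with $V(x)=|x|^2/d$; other multiples of $|x|^2$ reduce to this by scaling. For $\beta=\infty$, a statement said to hold with high probability holds for every energy minimizer.

\subsection{Notations}
Put $L=n^{1/d}$ and $b=\beta L^{d-2}$. Domains $U$ and test functions $f$ live on the unit torus. Everywhere else we dilate by $L$, so that the points have density one. The dilated configuration is called $X$, and its density is proportional to $e^{-bH}$, where in the two models
\[
H=\sum_{i\ne j}G_L(x_i-x_j),\qquad\text{respectively}\qquad H=\sum_{i\ne j}g(x_i-x_j)+\frac1d\sum_i|x_i|^2 .
\]
Here $G_L=L^{2-d}G(\cdot/L)$ is the Green function of $\T_L=\R^d/L\Z^d$. In the periodic case we also regard $X$ as a periodic subset of $\R^d$. In the trapped case $\cB$ is the ball of volume $n$ centred at $0$.

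We write $e(t)=e^{2\pi it}$ and $\hat F(k)=\int F(x)e(-k\cdot x)\,dx$, so that $\hat g(k)=(4\pi^2|k|^2)^{-1}$. On $\T_L$, frequencies run over $L^{-1}\Z^d$, and $\rho_k=\sum_ie(k\cdot x_i)$.

A \emph{copy} of $\Lambda$ is its image under an isometry. An \emph{orientation} is an element of the compact manifold $\cO=\{O\Lambda:O\in O(d)\}$. Some copy of $\Lambda$ contains $2\Z^d$, because $\Lambda$ contains $d$ orthogonal vectors of length $2$ \cite[Chapter 4]{CS}. Hence, if $L$ is an even integer, there are copies invariant under $L\Z^d$. We then say that \emph{$L$ is even}, and call such copies \emph{compatible}.

Fix any radius $r\ge2$. For a copy $\Lambda'$, consider bijections from a subset of $X$ containing $X\cap B(x,r)$ onto a subset of $\Lambda'$ containing $\Lambda'\cap B(x,r)$. Let $\dev(x;\Lambda')=\dev_r(x;\Lambda')$ be the infimum of all $\eta$ such that some such bijection moves no point by more than $\eta$, truncated at $1$. For $\theta\in\cO$ put
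\[
\dev(x;\theta)=\inf_{a\in\R^d}\dev(x;a+\theta),\qquad \osc(z,R)=\inf_{\theta\in\cO}\fint_{B(z,R)}\dev(x;\theta)\,dx .
\]
So $\osc(z,R)$ is small when most of $B(z,R)$ is crystalline with one orientation.

We always take $n$ large. Constants $c,C$ may depend on $d$, $r$, $U$ and $f$, and on $\beta$ in statements where $\beta$ is fixed.

\subsection{Statements of the theorems}
Let $\xi$ be uniform on $\R^d/\Lambda$, and define, as a series in $L^2$,
\begin{equation}\label{YR}
Y_R=\frac1\pi\sum_{\kappa\in\Lambda\setminus\{0\}}\frac{\cos(2\pi R|\kappa|-\pi/4)}{|\kappa|^{(d+1)/2}}\,e(\kappa\cdot\xi).
\end{equation}

\begin{maintheorem}[Macroscopic fluctuations]\label{t:fluct}
Consider the periodic gas with $\beta\in(0,\infty)$ fixed, and let $L\to\infty$ through even integers.
\begin{enumerate}
\item Let $U$ be a ball of radius $\varrho<1/2$, and let $R=\varrho L$. There is a coupling under which
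\[
\E\Big|\frac{N(U)-\E N(U)}{R^{(d-1)/2}}-Y_R\Big|^2\longrightarrow0 .
\]
Moreover $c\,n^{\frac{d-1}d}\le\Var N(U)\le C\,n^{\frac{d-1}d}$.
\item For every such ball there is a subsequence along which $R^{-(d-1)/2}(N(U)-\E N(U))$ converges in law to a nonconstant random variable that is bounded below. In particular $N(U)$ satisfies no central limit theorem.
\item Let $U\subset(0,1)^d$ be open and convex. Suppose that exactly one of its two supporting hyperplanes orthogonal to the first axis meets $\partial U$ in a set of positive area. Then
\[
\Var N(U)\ge c\,n^{2-\frac4d}.
\]
\end{enumerate}
\end{maintheorem}

The domain in (3) can have a $C^\infty$ boundary. For such a domain the hierarchical gas has variance $n^{(d-1)/d}$ up to logarithms \cite[Theorem 1]{GS}. The Euclidean gas has variance at least of order $n^{3/2}$ when $d=8$, and $n^{11/6}$ when $d=24$. The reason is the following theorem.

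\begin{maintheorem}[Crystallization]\label{t:cryst}
Consider the periodic gas with $\beta\in(0,\infty]$ fixed. With probability at least $1-e^{-n}$ the following hold.
\begin{enumerate}
\item For every large $n$, there is one orientation $\theta$ with $\fint_{\T_L}\dev(x;\theta)\,dx\le CL^{-1/3}$.
\item If $L$ is even, there is one compatible copy $\Lambda'$ with $\fint_{\T_L}\dev(x;\Lambda')\,dx\le CL^{2-d/2}\sqrt{\log L}$.
\end{enumerate}
\end{maintheorem}

The underlying deterministic statement is as follows.

\begin{maintheorem}[Stability of the ground states]\label{t:stab}
Let $X$ be a configuration on $\T_L$ with $H(X)\le\min H+\eps n$. If $L$ is not even, assume $\eps\ge L^{-4/3}$. Then for every $R\ge1$,
\[
\fint_{\T_L}\osc(z,R)\,dz\le C\big(\sqrt\eps+R\eps\big).
\]
\end{maintheorem}

By Lemma \ref{l:typ} below, a typical configuration at any $b\ge2$ satisfies the hypothesis with $\eps=C(L^{-4/3}+b^{-1}\log b)$. So at fixed large $b$ the gas is ordered up to distances of order $b/\log b$, uniformly in large $n$.

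\begin{maintheorem}[Macroscopic grains in the trap]\label{t:trap}
Consider the trapped gas with $\beta\in(0,\infty]$ fixed. With probability at least $1-e^{-n}$, for all $\varrho\in[1/L,1]$,
\[
\frac1n\int_{\{z:\,B(z,2\varrho L)\subset\cB\}}\osc(z,\varrho L)\,dz\le C\big(\varrho+L^{-1/2}\big).
\]
\end{maintheorem}

Finally, let $X(f)$ be the sum of $f$ over the points of the undilated gas. The bound of \cite{Ser,CH} corresponds to a variance of order $n^{2-4/d}$. We halve this exponent.

\begin{maintheorem}[Smooth linear statistics]\label{t:smooth}
For the periodic gas with $\beta\in(0,\infty)$ fixed, $L$ even and $f\in C^\infty(\R^d/\Z^d)$,
\[
\Var X(f)\le C\,n^{\frac{d-2}d}\log^2n .
\]
\end{maintheorem}

\section{Ideas of the proofs}
As in \cite{PS}, we write $g$ as a superposition of Gaussians and use the auxiliary functions of \cite{CKMRV}. This turns the Hamiltonian, up to a constant, into a sum $\cE$ of two nonnegative terms. One penalizes distances outside $\cS$, and the other penalizes variations of the density. We show that the first has nondegenerate zeros. A local version of the uniqueness argument of Cohn and Elkies \cite[Section 8]{CE} then shows that $X$ is close to a copy of $\Lambda$ outside a set of volume $O(\cE)$.

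The difficulty is to compare orientations at distant points. The lattice coordinates are multivalued, both their rotational and their translational parts may have monodromy around the defects, and we have no information about the geometry of the defect set. Rigidity estimates such as \cite{FJM}, and their versions with dislocations \cite{MSZ,CG}, start from a single-valued matrix field, which we do not have. We work instead with a function $Q$ of the orientation that is invariant under the symmetries of $\Lambda$. The identity behind Korn's inequality then gives
\[
\nabla Q=\operatorname{div}F+F^0,\qquad \int|F|^2+\int|F^0|\le C\cE ,
\]
where every term is single-valued. The two terms on the right produce the two terms in Theorem \ref{t:stab}.

For a single crystal we therefore need $\cE\ll L^{d-1}$. The temperature contributes only $O(L^2\log L)$. The mismatch between $n$ and the torus contributes $O(L^{d-4/3})$, as we see by straining and rotating the lattice suitably.

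For Theorem \ref{t:fluct} we compare $N(U)$ with the count for a randomly shifted lattice, a quantity studied since Kendall \cite{Ken}; see \cite{DF} for related non-Gaussian limits. The energy controls all frequencies except the lowest. For those we use a loop equation, as in \cite{AHM,LS,Ser}. Its error term is the first variation of a nonnegative functional that nearly vanishes, and so it is much smaller than in a general Coulomb gas.

\subsection{Further remarks}
We do not prove a phase transition at fixed $b$, and we say nothing about $d=3$. Our estimates give orientational order on the torus as soon as $b/(L\log b)\to\infty$. For even $L$ they give positional order as soon as $b/(L^4\log b)\to\infty$. Fixed $\beta$ corresponds to $b\asymp L^{d-2}$.

The harmonic approximation suggests that the variance in Theorem \ref{t:smooth} is in fact bounded; we have not proved this. We also do not know whether the trapped gas is a single crystal.

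\subsection{Organization of the article}
Section \ref{s:energy} decomposes the energy and estimates its typical size. Section \ref{s:rigid} proves Theorems \ref{t:cryst}, \ref{t:stab} and \ref{t:trap}. Section \ref{s:number} proves Theorem \ref{t:fluct}, and Section \ref{s:smooth} proves Theorem \ref{t:smooth}.

\section{The excess energy and its typical size}\label{s:energy}
\subsection{Splitting the Coulomb kernel}
Let $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, so that $g=\int_0^\infty p_t\,dt$. We use two results from \cite{CKMRV}: Theorem 1.9 there, and the inequalities that prove Theorem 1.4 there.
\begin{enumerate}
\item[(A)] Send a radial Schwartz function $F$ to the four sequences formed by the values and radial derivatives of $F$ and of $\hat F$ on $\cS$. This map is an isomorphism onto the space of quadruples of rapidly decreasing sequences.
\item[(B)] Let $\Pi F$ be the function that has the same first two sequences as $F$, and whose last two sequences vanish. Then $\Pi p_t\le p_t$ and $\widehat{\Pi p_t}\ge0$ for all $t>0$.
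\end{enumerate}
The map in (A) is continuous, so its inverse is continuous by the open mapping theorem. Put
\[
K_t=\Pi p_t,\qquad W_t=p_t-K_t,\qquad K=\int_0^\infty K_t\,dt,\qquad W=\int_0^\infty W_t\,dt .
\]

\begin{ppn}\label{p:split}
We have $g=W+K$, and:
\begin{enumerate}
\item $W-\int_0^1p_t\,dt$ and $\hat K-e^{-4\pi^2|k|^2}\hat g$ are Schwartz functions, and $\hat K=\hat g-\hat W$;
\item $W$ and $\hat K$ are nonnegative and vanish at the radii in $\cS$;
\item $W>0$ at every other radius, and $W''>0$ on $\cS$.
\end{enumerate}
\end{ppn}

\begin{proof}
As $t\to0$, the first two sequences of $p_t$ are $O(e^{-c/t})$ in every seminorm. By (A), so is $K_t$. As $t\to\infty$, the last two sequences of $p_t$ are $O(e^{-ct})$ in every seminorm, and hence so is $W_t$. This gives (1), and (2) follows from (B).

For (3), fix a radius $s>0$. Let $\ell(F)=(F-\Pi F)(s)$ if $s\notin\cS$, and let $\ell(F)=(F-\Pi F)''(s)$ if $s\in\cS$. This is a continuous functional on radial Schwartz functions, and $\ell(p_t)\ge0$ by (B). We must show that $\int_0^\infty\ell(p_t)\,dt>0$.

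If not, then $\ell(p_t)=0$ for all $t$. Differentiating in $t$, we see that $\ell$ annihilates every $|x|^{2j}e^{-\pi|x|^2}$. These span the radial Hermite functions, which are dense, so $\ell=0$. Now let $F$ be a radial bump function concentrated near the radius $s$, multiplied by $(|x|-s)^2$ if $s\in\cS$. Then $\Pi F=0$ and $\ell(F)\neq0$, a contradiction.
\end{proof}

We record some consequences. The function $\hat K$ is integrable, and there is $k_0\in(0,1)$ such that, for each fixed $\rho$,
\begin{gather}
W(x)\ge c|x|^{2-d}\quad(|x|\le1),\qquad W(x)\ge c_\rho\dist(|x|,\cS)^2\quad(|x|\le\rho),\label{Wlow}\\
\hat K(k)\ge\tfrac12\hat g(k)\quad(|k|\le k_0),\label{Klow}\\
W(x)+\hat K(x)\le C\dist(x,\Lambda)^2(1+|x|)^{-d-3}\quad(|x|\ge\tfrac12).\label{upper}
\end{gather}
Here \eqref{Klow} holds because $\hat W$ is bounded, and \eqref{upper} follows from Taylor's formula.

\subsection{The excess energy}
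For $y\in X$ let $w(y)=\sum_{y'\in X\setminus\{y\}}W(y-y')$. In the periodic case the sum includes all periodic images.

On $\T_L$, comparing Fourier coefficients shows that $G_L$ differs by a constant from the periodization of $W$ plus $\frac1n\sum_{k\ne0}\hat K(k)e(k\cdot x)$. Hence $H$ differs by a constant from
\begin{equation}\label{Etorus}
\cE(X)=\sum_{i=1}^nw(x_i)+\frac1n\sum_{k\ne0}\hat K(k)|\rho_k|^2 .
\end{equation}

In the trap, Newton's theorem shows that $2g*\ind_\cB+|x|^2/d$ equals a constant plus a function $V_{\rm eff}\ge0$ that vanishes on $\cB$. Let $\nu=\sum_i\delta_{x_i}-\ind_\cB$. Up to a constant, $H$ is the off-diagonal $g$-energy of $\nu$ plus $\sum_iV_{\rm eff}(x_i)$. Split $g=W+K$ and use $W*\ind_\cB=\hat W(0)-W*\ind_{\cB^c}$. We find that $H$ differs by a constant from
\begin{equation}\label{Etrap}
\cE(X)=\sum_{i=1}^nw(x_i)+\int\hat K|\hat\nu|^2+\sum_{i=1}^n\big(V_{\rm eff}+2W*\ind_{\cB^c}\big)(x_i).
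\end{equation}
Every term in \eqref{Etorus} and \eqref{Etrap} is nonnegative.

\subsection{Trial configurations}
\begin{lem}\label{l:trial}
On $\T_L$ there is a $1$-separated configuration with $\cE\le CL^{d-4/3}$. If $L$ is even, there is one with $\cE=0$.
\end{lem}

\begin{proof}
For even $L$, a compatible copy has $\cE=0$ by Proposition \ref{p:split}(2).

In general, choose a matrix $B$ of determinant $1$ with $B\Z^d\in\cO$ whose first column is $\lambda(1,\sqrt2,0,\dots,0)$, with $\lambda>0$. Round the entries of $LB^{-1}$ to integers. The resulting matrix has determinant $n+O(L^{d-1})$. Adding integers $a_1,a_2$ to the first two entries of its first row changes the determinant by
\[
\lambda L^{d-1}(a_1+\sqrt2a_2)+O\big((|a_1|+|a_2|)L^{d-2}\big).
\]
Since $\sqrt2$ is badly approximable, the numbers $a_1+\sqrt2a_2$ with $|a_i|\le CL^{1/3}$ are $CL^{-1/3}$-dense in any fixed bounded interval. So there is an integer matrix $M=LB^{-1}+O(L^{1/3})$ with
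\[
n\le n':=\det M\le n+CL^{d-4/3}.
\]

The lattice $\Lambda_1=LM^{-1}\Z^d$ contains $L\Z^d$ and has $n'$ points in $\T_L$. Both it and its dual $\Lambda_1^*$ are images of $B\Z^d$ under matrices $I+O(L^{-2/3})$. Keep a uniformly random set of $n$ of the $n'$ points. Then $|\rho_k|=n$ for $k\in\Lambda_1^*$, and $|\rho_k|^2$ has mean $n(n'-n)/(n'-1)$ for all other $k$. So the mean of $\cE$ is at most
\[
n\sum_{v\in\Lambda_1\setminus\{0\}}W(v)+n\sum_{\kappa\in\Lambda_1^*\setminus\{0\}}\hat K(\kappa)+\frac{n'-n}{n'-1}\sum_{k\ne0}\hat K(k).
\]
By \eqref{upper} the first two terms are $O(nL^{-4/3})$. The last sum is $O(n)$, so the third term is $O(n'-n)$.
\end{proof}

For the trap, let $\mathcal C$ be the Voronoi cell of $\Lambda$ and let $P=\{p\in\Lambda:p+\mathcal C\subset\cB\}$. Let $S$ be the part of $\cB$ outside these cells. Its volume is the integer $s=n-|P|\le CL^{d-1}$.

\begin{lem}\label{l:trialtrap}
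Let $X$ consist of $P$ and $s$ independent uniform points of $S$. Then $\cE(X)$ has mean at most $CL^{d-1}$.
\end{lem}

\begin{proof}
Pairs of points of $P$ contribute nothing to $\sum w(x_i)$. The other pairs contribute $O(s)$ on average, since $W$ is integrable and $S$ is at distance at least $1/2$ from $P$. The last term of \eqref{Etrap} is $O(L^{d-1})$, since $W*\ind_{\cB^c}(x)\le C(1+\dist(x,\cB^c))^{-2}$.

The random variable $\hat\nu(k)$ has variance at most $s$. Its mean is $(1-\hat\ind_{\mathcal C}(k))\sigma(k)$, where $\sigma(k)=\sum_{p\in P}e(-k\cdot p)$ is $\Lambda$-periodic. By the symmetry of $\mathcal C$ we have $|1-\hat\ind_{\mathcal C}(k)|\le C\min(1,|k|^2)$. Let $v_1,\dots,v_d$ be a basis of $\Lambda$. Then \eqref{upper} gives, for all $k$,
\[
\hat K(k)\,|1-\hat\ind_{\mathcal C}(k)|^2\le C(1+|k|)^{-d-3}\sum_j|e(k\cdot v_j)-1|^2 .
\]
By Parseval's identity on $\R^d/\Lambda$, the mean of $\int\hat K|\hat\nu|^2$ is therefore at most
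\[
s\int\hat K+C\sum_j|P\,\triangle\,(P+v_j)|\le CL^{d-1}.\qedhere
\]
\end{proof}

\subsection{The energy under the Gibbs measure}
Let $\cE_0$ be the bound from the relevant lemma: $0$ on $\T_L$ with $L$ even, $CL^{d-4/3}$ on $\T_L$ otherwise, and $CL^{d-1}$ in the trap. Thus $\min\cE\le\cE_0$.

\begin{lem}\label{l:typ}
Let $b\ge2$ and $\eps_0=\cE_0/n+b^{-1}\log b$. Then, with $C$ independent of $b$,
\[
\mathbb P(\cE>Cn\eps_0)\le e^{-n},\qquad \E\,\cE\le Cn\eps_0,\qquad \E\,\cE^2\le C(n\eps_0)^2 .
\]
\end{lem}

\begin{proof}
In the trial configuration, replace each lattice point by an independent uniform point in the ball of radius $a=b^{-1/2}/4$ around it. The functions $g$ and $G_L-|x|^2/(2dn)$ are superharmonic, so the mean energy increases by at most $Cna^2$. Apply Jensen's inequality and sum over the labellings of the points. This gives
\[
\int e^{-b\cE}\,dx_1\cdots dx_n\ge n!\,|B(0,a)|^n\,e^{-b\cE_0-Cn}.
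\]
In the trap we used that there are $n!/s!$ labellings and that $s^s\ge s!$.

On the other hand $\int e^{-b\cE/2}\le(Cn)^n$. This is clear on $\T_L$. In the trap it follows from $\int e^{-V_{\rm eff}}\le Cn$, which holds by scaling and the quadratic growth of $V_{\rm eff}$. Hence $\E e^{b\cE/2}\le\exp(b\cE_0+Cn\log b)$, and Markov's inequality gives all three bounds.
\end{proof}

\section{Rigidity of configurations with low energy}\label{s:rigid}
Subsection \ref{ss:local} shows that $X$ is close to a copy of $\Lambda$ wherever a local energy is small. Subsection \ref{ss:charts} glues these copies into lattice coordinates. Subsection \ref{ss:key} contains the key estimate. The last two subsections deduce the theorems.

\subsection{Local structure}\label{ss:local}
Fix a Schwartz function $h\ge0$ with $\int h=1$ and with $\hat h$ supported in $B(0,k_0)$. For instance, take a multiple of $|\varphi|^2$, where $\hat\varphi$ is a bump function supported in $B(0,k_0/2)$. Write $h*X=\sum_{y\in X}h(\cdot-y)$ and $\omega(x)=(1+|x|)^{-d-2}$. The \emph{local energy} is
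\[
m(x)=\sum_{y\in X}\omega(x-y)\,w(y)+\int\omega(x-z)\,|h*X(z)-1|^2\,dz .
\]
It satisfies $|\nabla m|\le(d+2)m$, so its values at nearby points are comparable. By \eqref{Klow} and Parseval's identity,
\begin{equation}\label{intm}
\int_{\T_L}m\le C\cE\quad\text{on the torus},\qquad\int_\cB m\le C(\cE+L^{d-1})\quad\text{in the trap}.
\end{equation}
For the second bound, write $h*X-1=h*\nu-h*\ind_{\cB^c}$. Since $0\le h*\ind_{\cB^c}\le1$, the last term contributes at most a constant times
\[
\int(\omega*h)(v)\,|\cB\setminus(\cB+v)|\,dv\le CL^{d-1}.
\]

\begin{lem}\label{l:local}
For every $\rho$ there are $\delta_\rho,C_\rho>0$ with the following property. If $m(x)\le\delta_\rho$, then some copy $\Lambda'$ satisfies $\dev_\rho(x;\Lambda')\le C_\rho\sqrt{m(x)}$.
\end{lem}

\begin{proof}
We may take $x=0$ and $\rho$ large.

\emph{Step 1: compactness.} Let $X_j$ be configurations with $m(0)\to0$. We claim that a subsequence converges locally to a copy of $\Lambda$.

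On each ball, $w(y)\to0$ uniformly over $y\in X_j$. By \eqref{Wlow}, a subsequence converges locally, without multiplicities, to a set $X_\infty$ all of whose distances lie in $\cS$. A point with a neighbour within distance $1$ has $w(y)\ge c$, so all such points together contribute $o(1)$ to $h*X_j(z)$, for each fixed $z$. The remaining points are $1$-separated. Hence $h*X_j\to h*X_\infty$ pointwise, and Fatou's lemma gives $h*X_\infty\equiv1$. In particular $X_\infty$ has density one.

Fix $y_0\in X_\infty$. By polarization, the vectors of $X_\infty-y_0$ have integer inner products and even squared lengths. They therefore generate an even lattice $\Lambda''$, which has full rank. Its covolume is at least $1$, because its Gram determinant is a positive integer. It is at most $1$, because $\Lambda''$ contains a set of density one. So $\Lambda''$ is self-dual, and Poisson summation gives $h*(y_0+\Lambda'')\equiv1$. As $h\ge0$, this forces $X_\infty=y_0+\Lambda''$.

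Thus $\Lambda''$ is even and unimodular, and when $d=24$ it has no vector of squared length $2$. These properties characterize $\Lambda$ up to isometry \cite[Chapters 12 and 16]{CS}. This proves the claim.

\emph{Step 2: the linear bound.} Fix a small $\eta=\eta(\rho)$. By Step 1, if $\delta_\rho$ is small, there is a matching $p\mapsto y_p$ between a copy of $\Lambda$ and $X$ that covers $B(0,\rho+2)$ and moves points by at most $\eta$. Consider matched points in $B(0,\rho+3)$. The element of $\cS$ nearest to $|y_p-y_q|$ is $|p-q|$, so \eqref{Wlow} gives
\[
\big||y_p-y_q|^2-|p-q|^2\big|\le C\sqrt{m(0)} .
\]
Choose $p_0,\dots,p_d\in B(0,\rho)$ such that the $p_i-p_0$ form a fixed basis of the lattice. By polarization, the linear map sending $p_i-p_0$ to $y_{p_i}-y_{p_0}$ is within $C\sqrt{m(0)}$ of an orthogonal map $O$, and $|O-I|\le C\eta$. Taking inner products with the vectors $y_{p_i}-y_{p_0}$, we get
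\[
|y_p-y_{p_0}-O(p-p_0)|\le C\sqrt{m(0)}
\]
for all matched $p$. The image of the copy under $p\mapsto y_{p_0}+O(p-p_0)$ is the required $\Lambda'$.
\end{proof}

\subsection{Lattice coordinates}\label{ss:charts}
Let $\Iso(\Lambda)$ be the group of isometries of $\R^d$ preserving $\Lambda$, and let $\Aut(\Lambda)$ be its finite subgroup fixing $0$. A \emph{chart} on an open set assigns to a neighbourhood of each point a smooth map $y$ into $\R^d$, in such a way that any two of these maps differ locally by composition with an element of $\Iso(\Lambda)$. We write $A=\nabla y$, and let $O_x^{\mathsf T}$ be the orthogonal factor in the polar decomposition of $A(x)$. Then
\[
\theta(x)=O_x\Lambda\in\cO\qquad\text{and}\qquad\Lambda_x=x+O_x(\Lambda-y(x))
\]
do not depend on the branch.

\begin{lem}\label{l:chart}
For some $\delta>0$ there is a chart on $\Omega=\{m<\delta\}$ such that, for $x\in\Omega$,
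\[
|A(x)-O_x^{\mathsf T}|+|\nabla A(x)|+\dev_{r+1}(x;\Lambda_x)\le C\sqrt{m(x)} .
\]
If $X$ is periodic, so is the chart.
\end{lem}

\begin{proof}
Take a cubic grid $\{x_\alpha\}$ of mesh comparable to $1$. Take a smooth partition of unity $\{\chi_\alpha\}$ with bounded derivatives, with $\chi_\alpha$ supported in $B(x_\alpha,1)$. Fix $\rho$ large compared with $r$. Whenever $m(x_\alpha)\le\delta_\rho$, Lemma \ref{l:local} gives an isometry $y_\alpha$ with
\[
\dev_\rho\big(x_\alpha;y_\alpha^{-1}(\Lambda)\big)\le C\sqrt{m(x_\alpha)} .
\]
In the periodic case we make all these choices periodically.

Let $x\in\Omega$. If $\delta$ is small, $y_\alpha$ is defined for all $x_\alpha\in B(x,2)$. For two such indices $\alpha,\alpha'$, the isometry $y_{\alpha'}\circ y_\alpha^{-1}$ sends each point of $\Lambda\cap B(y_\alpha(x),\rho/2)$ to within $C\sqrt{m(x)}$ of a point of $\Lambda$. Apply this to an affine basis of $\Lambda$. Its Gram matrix and that of the nearby lattice points are integral and close, so they are equal. Hence there is $\sigma\in\Iso(\Lambda)$ with
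\[
|\sigma\circ y_\alpha-y_{\alpha'}|\le C\sqrt{m(x)}\quad\text{on }B(x,1).
\]
This $\sigma$ is unique, because every element of $\Iso(\Lambda)$ other than the identity moves some point of any unit ball by at least a fixed constant.

Fix $\alpha'$, call these elements $\sigma_\alpha$, and set $y=\sum_\alpha\chi_\alpha\,\sigma_\alpha\circ y_\alpha$ on $B(x,1)$. Affine maps commute with convex combinations. So, by uniqueness, a different choice of $\alpha'$ or of $x$ changes $y$ by an element of $\Iso(\Lambda)$, and we have a chart. Finally,
\[
y-y_{\alpha'}=\sum_\alpha\chi_\alpha\,(\sigma_\alpha\circ y_\alpha-y_{\alpha'})
\]
is $O(\sqrt{m(x)})$ in $C^2(B(x,1))$, which gives the estimates.
\end{proof}

Give $\cO$ the distance $\dist(\theta,\theta')=\min\{|O-O'|:O\Lambda=\theta,\ O'\Lambda=\theta'\}$. For $\theta\in\cO$, put $D_\theta(x)=\dist(\theta(x),\theta)$ on $\Omega$, and $D_\theta=1$ elsewhere. Rotating $\Lambda_x$ about $x$ shows that
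\begin{equation}\label{devD}
\dev(x;\theta)\le C\big(\sqrt{m(x)}+D_\theta(x)\big)\qquad\text{for all }x .
\end{equation}

\subsection{The key estimate}\label{ss:key}
\begin{ppn}\label{p:rigid}
Let $R\ge1$, $z\in\R^d$ and $\mu=\fint_{B(z,2R)}m$. There is $\theta\in\cO$ with
\[
\fint_{B(z,R)}D_\theta\le C\big(\sqrt\mu+R\mu\big).
\]
\end{ppn}

\begin{proof}
\emph{Step 1: a single-valued identity.} Fix a smooth embedding $\iota$ of the compact manifold $\cO$ in a Euclidean space; it is bi-Lipschitz. Then $\iota(\theta(x))=\Phi(A(x))$, where $\Phi$ is smooth near $O(d)$ and $\Phi(\sigma A)=\Phi(A)$ for $\sigma\in\Aut(\Lambda)$.

The matrix $M=A^{\mathsf T}A$ is single-valued, and $|M-I|\le C\sqrt m$. Since $A$ is locally a gradient,
\[
(A^{\mathsf T}\partial_jA)_{il}=\partial_iy\cdot\partial_j\partial_ly=\tfrac12\big(\partial_jM_{il}+\partial_lM_{ij}-\partial_iM_{jl}\big).
\]
For any matrix $T$, the expression $D\Phi(A)[(A^{\mathsf T})^{-1}T]$ is unchanged when $A$ is replaced by $\sigma A$. By the chain rule, therefore,
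\[
\partial_j\Phi(A)=\sum_lB_{jl}(A)\,\partial_l(M-I),
\]
where the $B_{jl}(A)$ are linear maps that depend smoothly on $A$ and are invariant under $\Aut(\Lambda)$. In particular they are single-valued on $\Omega$, and $|\nabla(B_{jl}(A))|\le C\sqrt m$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\zeta=\chi(4m/\delta)$. It is supported in $\Omega$, and
\begin{equation}\label{zeta}
|\nabla\zeta|+\ind_{\{\zeta<1\}}\le Cm .
\end{equation}
Define $Q=\zeta\,\Phi(A)$ and $F_{jl}=\zeta\,B_{jl}(A)(M-I)$, extended by zero to $\R^d$. The product rule gives
\begin{equation}\label{Qid}
\partial_jQ=\sum_l\partial_lF_{jl}+F^0_j,\qquad|F|\le C\sqrt m,\qquad|F^0|\le Cm .
\end{equation}
Indeed, each term of $F^0$ contains either $\nabla\zeta$ or the product of $M-I$ with $\nabla(B_{jl}(A))$.

\emph{Step 2: integration.} Take $\varphi\in C_c^\infty(B(0,1))$ with $\int\varphi=1$, and put $\varphi_R=R^{-d}\varphi(\cdot/R)$. Then
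\[
Q(x)-\varphi_R*Q(x)=\int_0^1\!\!\int\varphi_R(v)\,v\cdot\nabla Q(x-sv)\,dv\,ds=\sum_jT_j*\partial_jQ(x).
\]
The kernels $T_j$ defined by this formula are supported in $B(0,R)$. They satisfy $\|T_j\|_1\le CR$ and
\[
|k|\,|\hat T_j(k)|\le\int_0^1R|k|\,\big|\widehat{v_j\varphi}(sRk)\big|\,ds\le C .
\]
Insert \eqref{Qid}. On $B(z,R)$ only the values of $F$ and $F^0$ in $B(z,2R)$ matter. Use Plancherel's theorem for the term with $F$, and Young's inequality for the term with $F^0$. This gives
\[
\fint_{B(z,R)}|Q-\varphi_R*Q|\le C(\sqrt\mu+R\mu).
\]
Again by \eqref{Qid}, on $B(z,R)$ we have
\[
R\,|\nabla(\varphi_R*Q)|\le C\fint_{B(z,2R)}(|F|+R|F^0|)\le C(\sqrt\mu+R\mu).
\]
So $\fint_{B(z,R)}|Q-q|\le C(\sqrt\mu+R\mu)$ for the constant $q=\varphi_R*Q(z)$.

Choose $\theta$ with $\iota(\theta)$ nearest to $q$. Where $\zeta=1$ we have $|\iota(\theta(x))-\iota(\theta)|\le2|Q(x)-q|$. By \eqref{zeta}, the rest of the ball has relative volume at most $C\mu$.
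\end{proof}

\subsection{Orientational order}
By \eqref{devD} and Proposition \ref{p:rigid},
\begin{equation}\label{oscb}
\osc(z,R)\le C\Big(\fint_{B(z,2R)}m\Big)^{1/2}+CR\fint_{B(z,2R)}m .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:stab}]
The hypothesis and Lemma \ref{l:trial} give $\cE(X)\le C\eps n$. Average \eqref{oscb} over $z\in\T_L$, and use Jensen's inequality and \eqref{intm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cryst}(1)]
Since $b\asymp L^{d-2}$ or $b=\infty$, Lemmas \ref{l:trial} and \ref{l:typ} give $\cE\le CnL^{-4/3}$ with the stated probability. Apply \eqref{oscb} to the ball $B(0,\sqrt d\,L)$, which contains a period cell. The bound is $C(L^{-2/3}+L^{-1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trap}]
With the stated probability $\cE\le CL^{d-1}$, so $\frac1n\int_\cB m\le C/L$ by \eqref{intm}. Integrate \eqref{oscb} with $R=\varrho L$ over the admissible centres $z$.
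\end{proof}

\subsection{Positional order}
For even $L$, Lemma \ref{l:typ} gives $\cE/n\le CL^{2-d}\log L=o(L^{-4})$ with probability at least $1-e^{-n}$. So Theorem \ref{t:cryst}(2) follows from the next statement.

\begin{ppn}\label{p:pos}
There is $c>0$ with the following property. If $L$ is even and $\eps:=\cE/n\le cL^{-4}$, then some compatible copy $\Lambda'$ satisfies $\fint_{\T_L}\dev(x;\Lambda')\,dx\le CL\sqrt\eps$.
\end{ppn}

\begin{proof}
Averages in this proof are over the ball $B(0,2\sqrt d\,L)$. Since $L\eps\le\sqrt\eps$, Proposition \ref{p:rigid} gives $\theta=O\Lambda$ with $\fint D_\theta\le C\sqrt\eps$. Fix a small constant $\eta$ and put $\zeta'=\zeta\,\chi(D_\theta/\eta)$. Then
\[
|\nabla\zeta'|+\ind_{\{\zeta'<1\}}\le C(m+D_\theta).
\]

On $\Omega\cap\{D_\theta<3\eta\}$, use only those branches of the chart for which $|O_x-O|<3\eta$. If $\eta$ is small, these differ by translations in $\Lambda$. They satisfy $|A^{\mathsf T}-O|\le C(\sqrt m+D_\theta)$. Let $\kappa_1,\dots,\kappa_d$ be a fixed basis of $\Lambda$. As $\Lambda$ is self-dual, the functions $\zeta'e(\kappa_i\cdot y)$ are single-valued, Lipschitz and $L\Z^d$-periodic. Put
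\[
\phi_i(x)=\zeta'(x)\,e\big(\kappa_i\cdot y(x)-O\kappa_i\cdot x\big).
\]
Then $|\nabla\phi_i|\le C(m+\sqrt m+D_\theta)$, so $\fint|\nabla\phi_i|\le C\sqrt\eps$. Also $|\phi_i|=\zeta'$. By the Poincar\'e inequality there are constants $c_i$ of modulus one with
\begin{equation}\label{phase}
\fint|\phi_i-c_i|\le CL\sqrt\eps .
\end{equation}

Translating $x$ by $L$ along the $j$th axis multiplies $\phi_i$ by $e(-L(O\kappa_i)_j)$. By \eqref{phase}, this factor is within $CL\sqrt\eps$ of $1$. So $O\kappa_i$ is within $C\sqrt\eps$ of a vector $\kappa_i'\in L^{-1}\Z^d$. The numbers $\kappa_i'\cdot\kappa_j'-\kappa_i\cdot\kappa_j$ lie in $L^{-2}\Z$ and are $O(\sqrt\eps)$. If $c$ is small, they vanish. Thus $\kappa_i'=O'\kappa_i$ for an orthogonal $O'$ with $|O'-O|\le C\sqrt\eps$. We have $O'\Lambda\subset L^{-1}\Z^d$, and passing to duals gives $O'\Lambda\supset L\Z^d$.

Choose $a$ with $c_i=e(-O'\kappa_i\cdot a)$ for all $i$, and let $\Lambda'=a+O'\Lambda$. At a point $x$ of the ball where $\zeta'=1$,
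\[
\dist\big(y(x)-O'^{\mathsf T}(x-a),\Lambda\big)\le C\sum_i|\phi_i(x)-c_i|+CL\sqrt\eps .
\]
Now compare $\Lambda'=x+O'(\Lambda-O'^{\mathsf T}(x-a))$ with $\Lambda_x=x+O_x(\Lambda-y(x))$. By Lemma \ref{l:chart},
\[
\dev(x;\Lambda')\le C\Big(\sqrt m+D_\theta+\sum_i|\phi_i-c_i|+L\sqrt\eps\Big).
\]
Average this bound, and use $\dev\le1$ where $\zeta'<1$.
\end{proof}

\section{Fluctuations of the number of points}\label{s:number}
From now on the gas is periodic, $L$ is even and $\beta\in(0,\infty)$ is fixed. Thus $\eps_0\asymp L^{2-d}\log L$. We write $\eps=\cE/n$.

Choose measurably a compatible copy $\Lambda'$ as in Theorem \ref{t:cryst}(2). On the exceptional event, take any compatible copy. Let $\rho_k'$ be the analogue of $\rho_k$ for $\Lambda'$. Then $|\rho_k'|=n$ if $k$ belongs to the lattice $\Lambda'-\Lambda'$, and $\rho_k'=0$ otherwise.

\subsection{Long waves}
Let $\tau=C_0\log n$, where $C_0$ is a large constant.

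\begin{ppn}\label{p:ward}
For $0<|k|\le\tau^{-1/2}$,
\[
\E|\rho_k|^2\le C\Big(\frac{n|k|^2}b+|k|^4\,\tau\,n^2\eps_0\Big).
\]
\end{ppn}

\begin{proof}
Define $\cE_t$ by \eqref{Etorus} with $W_t,K_t$ in place of $W,K$, and let $\cE_<=\int_0^\tau\cE_t\,dt$. By (B), $0\le\cE_<\le\cE$ for \emph{every} configuration. Put $g_\tau=\int_0^\tau p_t\,dt$ and $\gamma(q)=\hat g(q)e^{-4\pi^2\tau|q|^2}$. By Poisson summation, up to additive constants,
\[
\cE_<=\sum_i\sum_{y\in X\setminus\{x_i\}}g_\tau(x_i-y),\qquad \cE_>:=\cE-\cE_<=\frac1n\sum_{q\ne0}\gamma(q)|\rho_q|^2 .
\]
For a periodic vector field $\psi$, write $\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i}$.

\emph{Step 1: the short-range part.} Let $\psi$ be real and $1$-Lipschitz. For $|s|\le1/2$, let $u(s)$ be the value of $\cE_<$ at the points $x_i+s\psi(x_i)$. Since $|\nabla^2g_\tau(v)|\le C|v|^{-d}e^{-c|v|^2/\tau}$,
\[
|u''(s)|\le C\sum_i\sum_{y\in X\setminus\{x_i\}}|x_i-y|^{2-d}e^{-c|x_i-y|^2/\tau}.
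\]
By \eqref{Wlow}, pairs within distance $1$ contribute at most $C\cE$. To treat the others, divide $\T_L$ into cubes of diameter between $1/2$ and $1$, and let $N_j$ be their occupation numbers. Then $\sum N_j^2\le n+C\cE$, again by \eqref{Wlow}. By Young's inequality these pairs contribute at most $C\tau\sum N_j^2$. So $|u''|\le C\tau(n+\cE)$.

Since $u\ge0$ and $u(0)\le\cE$, Taylor's formula gives $|u'(0)|\le\cE/s+Cs\tau(n+\cE)$ for $0<s\le1/2$. Optimizing in $s$,
\begin{equation}\label{short}
|\partial_\psi\cE_<|\le C\sqrt{\tau\,\cE\,(n+\cE)} .
\end{equation}
From now on $\psi(x)=k|k|^{-2}e(k\cdot x)$. Its real and imaginary parts are $2\pi$-Lipschitz, so \eqref{short} applies.

\emph{Step 2: the long-range part.} We have $\partial_\psi\rho_q=2\pi i\,(k\cdot q)|k|^{-2}\rho_{q+k}$. In $\partial_\psi\cE_>$, separate the term $q=-k$ and symmetrize the others under $q\mapsto-q-k$. This gives
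\[
\partial_\psi\cE_>=-4\pi i\,\gamma(k)\rho_k+\frac{2\pi i}{n|k|^2}\sum_{q\ne0,-k}k\cdot\big(q\gamma(q)-(q+k)\gamma(q+k)\big)\rho_{-q}\,\rho_{q+k}.
\]
Put $\alpha(q)=|q|^{-1}e^{-c\tau|q|^2}$ with $c$ small. Then
\[
|q\gamma(q)-(q+k)\gamma(q+k)|\le C|k|\,\alpha(q)\,\alpha(q+k).
\]
For $|q|\ge2|k|$ this is the mean value theorem. For $|q|<2|k|$ it follows from the triangle inequality and $\tau|k|^2\le1$.

By the Cauchy--Schwarz inequality, the second term of $\partial_\psi\cE_>$ is at most $\frac Cn\sum_{q\ne0}\alpha(q)^2|\rho_q|^2$ in modulus. The frequencies $|q|\le k_0$ contribute at most $C\cE$, by \eqref{Klow}. The others contribute at most $Cn^2e^{-c\tau}\le1$, if $C_0$ is large. Together with \eqref{short} and Lemma \ref{l:typ}, this yields
\[
\partial_\psi\cE=-4\pi i\,\gamma(k)\rho_k+\mathcal R,\qquad\E|\mathcal R|^2\le C\tau n^2\eps_0 .
\]

\emph{Step 3: integration by parts.} The density $e^{-b\cE}$ is $C^1$, also at collisions. Hence
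\[
\E\Big[\partial_\psi\rho_{-k}+\rho_{-k}\sum_i\operatorname{div}\psi(x_i)-b\,\rho_{-k}\,\partial_\psi\cE\Big]=0 .
\]
Here $\partial_\psi\rho_{-k}=-2\pi in$ and $\sum_i\operatorname{div}\psi(x_i)=2\pi i\rho_k$. Therefore
\[
\big(1+2b\gamma(k)\big)\,\E|\rho_k|^2=n+\frac b{2\pi i}\,\E[\rho_{-k}\mathcal R].
\]
Since $\gamma(k)\ge c|k|^{-2}$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Comparison with the lattice}
Let $\varphi$ be supported in $B(0,1/2)$ and have Lipschitz constant $\ell$. Then
\begin{equation}\label{compare}
\Big|\sum_{y\in X}\varphi(y-x)-\sum_{p\in\Lambda'}\varphi(p-x)\Big|\le C\ell\big(\dev(x;\Lambda')+\sqrt{m(x)}\big).
\end{equation}
If $\dev(x;\Lambda')<1/4$, this follows from the matching. Otherwise, note that by \eqref{Wlow} the ball $B(x,1/2)$ contains at most $1+C\sqrt{m(x)}$ points of $X$.

\begin{lem}\label{l:sum}
As $L\to\infty$, $\displaystyle\ \frac1{n^2}\sum_{k\ne0}\frac{\E|\rho_k-\rho_k'|^2}{|k|^{d+1}}\to0$.
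\end{lem}

\begin{proof}
Put $k_1=L^{-3/4}$. Note that $\rho_k'=0$ for $0<|k|\le k_0$, and that the frequencies have density $n$. By Proposition \ref{p:ward}, the range $|k|\le k_1$ contributes at most
\[
C\big(k_1/b+n k_1^3\,\tau\eps_0\big)=O(L^{-1/4}\log^2L).
\]
By \eqref{Klow}, the range $k_1<|k|\le k_0$ contributes at most
\[
Ck_1^{1-d}\,\E\eps=O(L^{(5-d)/4}\log L).
\]

For the remaining frequencies, fix a smooth even function $\varphi\ge0$ supported in $B(0,1/10)$ with $\int\varphi=1$. Then $\hat\varphi\ge1/2$ on the unit ball. For $\lambda\ge1$ put $\varphi^\lambda=\lambda^d\varphi(\lambda\,\cdot)$. Parseval's identity, \eqref{compare} and \eqref{intm} give
\[
\frac1{n^2}\sum_{|k|\le\lambda}|\rho_k-\rho_k'|^2\le4\fint_{\T_L}|\varphi^\lambda*X-\varphi^\lambda*\Lambda'|^2\le C\lambda^{2d+2}\Big(\fint_{\T_L}\dev(x;\Lambda')\,dx+\eps\Big).
\]
For fixed $\lambda$, the expectation of this tends to $0$ by Theorem \ref{t:cryst}(2).

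Finally, there are at most $C\cE$ pairs within distance $1$ per period. So
\[
\frac1{n^2}\sum_{|k|\le\lambda}|\rho_k|^2\le\frac4n\sum_i\sum_{y\in X}(\varphi^\lambda*\varphi^\lambda)(x_i-y)\le C\lambda^d(1+\eps),
\]
and the same bound holds for $\rho_k'$. Summing over dyadic shells, the range $|k|>\lambda$ contributes at most $C/\lambda$, uniformly in $L$. Let $L\to\infty$ and then $\lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fluct}}
The law of $X$ is translation invariant. Hence $\E N(U)=n|U|$, and for every bounded function $f$ on the unit torus,
\begin{equation}\label{varformula}
\Var X(f)=\sum_{j\in\Z^d\setminus\{0\}}|\hat f(j)|^2\,\E|\rho_{j/L}|^2 .
\end{equation}

\emph{Part (1).} Let $\xi'$ be uniform on $\T_L$ and independent of $X$. Then $N(U)$ has the law of $N_1=\#(X\cap B(\xi',R))$. Let $N_2=\#(\Lambda'\cap B(\xi',R))$. The standard estimates for Bessel functions give, for all $k\ne0$,
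\begin{equation}\label{bessel}
\hat\ind_{B(0,R)}(k)=\frac{R^{(d-1)/2}}{\pi|k|^{(d+1)/2}}\Big(\cos\big(2\pi R|k|-\tfrac\pi4\big)+O\big(\tfrac1{1+R|k|}\big)\Big).
\end{equation}
Here we used that $(d+1)\pi/4\equiv\pi/4$ modulo $2\pi$. By Parseval's identity in $\xi'$ and Lemma \ref{l:sum},
\[
\E|N_1-N_2|^2=\frac1{n^2}\sum_{k\ne0}\big|\hat\ind_{B(0,R)}(k)\big|^2\,\E|\rho_k-\rho_k'|^2=o(R^{d-1}).
\]
Given $X$, apply an isometry that maps $\Lambda'$ to $\Lambda$. It maps $\xi'$ to a point $\xi$ that is uniform modulo $\Lambda$. Since balls are mapped to balls,
\[
N_2-n|U|=\sum_{\kappa\in\Lambda\setminus\{0\}}\hat\ind_{B(0,R)}(\kappa)\,e(\kappa\cdot\xi).
\]
By \eqref{bessel}, this equals $R^{(d-1)/2}(Y_R+O(1/R))$ in $L^2$. This gives the coupling.

The variance of $Y_R$ is bounded above, because $\sum_\kappa|\kappa|^{-d-1}<\infty$. It is bounded below by the terms of a fixed vector $\kappa$ and of $2\kappa$, because $\cos(t-\pi/4)$ and $\cos(2t-\pi/4)$ have no common zero.

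\emph{Part (2).} By Dirichlet's approximation theorem and a diagonal argument, there are even integers $L\to\infty$ along which $\dist(\varrho Ls,\Z)\to0$ for every $s\in\cS$. Along this sequence, $Y_R$ converges in $L^2$ to
\[
Y=\frac1{\pi\sqrt2}\sum_{\kappa\in\Lambda\setminus\{0\}}\frac{e(\kappa\cdot\xi)}{|\kappa|^{(d+1)/2}}=c\int_0^\infty t^{\frac{d+1}4-1}\Big(\sum_{v\in\Lambda}p_t(\xi+v)-1\Big)\,dt ,
\]
with $c>0$. The second equality follows by comparing Fourier coefficients. The bracket is at least $-1$, and it is $O(e^{-t})$ uniformly in $\xi$ for $t\ge1$. So $Y$ is bounded below. It is not constant, and hence it is not Gaussian.

\emph{Part (3).} Let $k=(L,0,\dots,0)$. This vector lies in $L\Z^d\subset\Lambda'-\Lambda'$, so $|\rho_k'|=n$, \emph{whatever the orientation of $\Lambda'$}. Take $\varphi$ as in the proof of Lemma \ref{l:sum}. Apply \eqref{compare} to $v\mapsto\varphi(v)e(k\cdot(x+v))$, whose Lipschitz constant is $O(L)$, and integrate over $x\in\T_L$. With probability tending to one,
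\[
|\rho_k-\rho_k'|\le CLn\Big(\fint_{\T_L}\dev(x;\Lambda')\,dx+\sqrt\eps\Big)\le CnL^{3-d/2}\sqrt{\log L}=o(n).
\]
So $\E|\rho_k|^2\ge n^2/2$ for large $L$. Keeping a single term in \eqref{varformula},
\[
\Var N(U)\ge\tfrac12n^2\,\big|\hat\ind_U(L^2,0,\dots,0)\big|^2 .
\]

Let $a(t)$ be the area of the section of $U$ at first coordinate $t$. By the Brunn--Minkowski inequality, $a^{1/(d-1)}$ is concave on the interval where it is positive. So $a$ is absolutely continuous on that interval. By hypothesis, its limit is some $a_0>0$ at one endpoint and $0$ at the other. Integration by parts and the Riemann--Lebesgue lemma give
\[
\big|\hat\ind_U(j,0,\dots,0)\big|=\frac{a_0+o(1)}{2\pi j}\qquad(j\to\infty).
\]
Therefore $\Var N(U)\ge cn^2L^{-4}=c\,n^{2-4/d}$. \qed

\section{Fluctuations of smooth linear statistics}\label{s:smooth}
We prove Theorem \ref{t:smooth} using \eqref{varformula}. For $|j|\le L\tau^{-1/2}$, Proposition \ref{p:ward} gives
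\[
\E|\rho_{j/L}|^2\le C\big(|j|^2+|j|^4L^{d-2}\log^2L\big).
\]
These frequencies contribute at most $CL^{d-2}\log^2L$. For the others, use $|\rho_{j/L}|\le n$ and the rapid decay of $\hat f$; they contribute $o(1)$. Since $L^{d-2}=n^{(d-2)/d}$, the theorem follows. \qed

\begin{thebibliography}{99}
\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov. Random normal matrices and Ward identities. \emph{Ann. Probab.} 43, 2015.
\bibitem{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49, 2021.
\bibitem{BL} X. Blanc and M. Lewin. The crystallization conjecture: a review. \emph{EMS Surv. Math. Sci.} 2, 2015.
\bibitem{BRR} K. J. B\"or\"oczky, D. Radchenko and J. P. G. Ramos. A quantitative stability result for the sphere packing problem in dimensions 8 and 24. \emph{J. Reine Angew. Math.} 808, 2024.
\bibitem{cha} S. Chatterjee. Rigidity of the three-dimensional hierarchical Coulomb gas. \emph{Probab. Theory Related Fields} 175, 2019.
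\bibitem{CCV} A. Cohen, H. Cohn and M. Viazovska. The stealthiest particle configurations in 8 and 24 dimensions. arXiv:2609.03121.
\bibitem{CH} A. Cohen and F. Hern\'andez. A simple bound on fluctuations in the 3D Coulomb gas. arXiv:2510.27129.
\bibitem{CE} H. Cohn and N. Elkies. New upper bounds on sphere packings I. \emph{Ann. of Math.} 157, 2003.
\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska. Universal optimality of the $E_8$ and Leech lattices and interpolation formulas. \emph{Ann. of Math.} 196, 2022.
\bibitem{CG} S. Conti and A. Garroni. Sharp rigidity estimates for incompatible fields as a consequence of the Bourgain Brezis div-curl result. \emph{C. R. Math. Acad. Sci. Paris} 359, 2021.
\bibitem{CS} J. H. Conway and N. J. A. Sloane. \emph{Sphere packings, lattices and groups}. Third edition, Springer, 1999.
\bibitem{DF} D. Dolgopyat and B. Fayad. Deviations of ergodic sums for toral translations I. Convex bodies. \emph{Geom. Funct. Anal.} 24, 2014.
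\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55, 2002.
\bibitem{GS} S. Ganguly and S. Sarkar. Ground states and hyperuniformity of the hierarchical Coulomb gas in all dimensions. \emph{Probab. Theory Related Fields} 177, 2020. arXiv:1904.05321.
\bibitem{GT} A. Giuliani and F. Theil. Long range order in atomistic models for solids. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{HMR} M. Heydenreich, F. Merkl and S. W. W. Rolles. Spontaneous breaking of rotational symmetry in the presence of defects. \emph{Electron. J. Probab.} 19, 2014.
\bibitem{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat. Large charge fluctuations in classical Coulomb systems. \emph{J. Statist. Phys.} 72, 1993.
\bibitem{Ken} D. G. Kendall. On the number of lattice points inside a random oval. \emph{Quart. J. Math.} 19, 1948.
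\bibitem{LR} R. Lachi\`eze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.
\bibitem{Leble} T. Lebl\'e. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.
\bibitem{LS} T. Lebl\'e and S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{Leb83} J. L. Lebowitz. Charge fluctuations in Coulomb systems. \emph{Phys. Rev. A} 27, 1983.
\bibitem{MY} Ph. A. Martin and T. Yalcin. The charge fluctuations in classical Coulomb systems. \emph{J. Statist. Phys.} 22, 1980.
\bibitem{MSZ} S. M\"uller, L. Scardia and C. I. Zeppieri. Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity. \emph{Indiana Univ. Math. J.} 63, 2014.
\bibitem{MS} C. B. Muratov and T. M. Simon. Wigner crystallization in the plane. arXiv:2612.00414.
\bibitem{NY} A. Nishry and O. Yakir. Large charge fluctuations in the hierarchical Coulomb gas. arXiv:2403.03603.
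\bibitem{OAI} OpenAI. Universal optimality of the triangular lattice. Preprint, github.com/openai/math, 2026.
\bibitem{PS} M. Petrache and S. Serfaty. Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture. \emph{Proc. Amer. Math. Soc.} 148, 2020.
\bibitem{Ser} S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.
\end{thebibliography}
\end{document}
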